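\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\dv}{div}

\title{Null controllability of the planar heat equation\\ with nonsmooth interfaces in the principal coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
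\maketitle

\begin{abstract}
We prove that the heat equation in a bounded planar domain is null controllable, in any time and from any open set, whenever the total variation of its scalar diffusion coefficient in each disc is bounded by a multiple of the radius. The coefficient may therefore jump by arbitrary amounts across interfaces that have corners, cusps, or junctions, that meet the boundary, or that are dense. The result follows from a spectral inequality with constant $\exp(C\lambda^{2/3+\eps})$ and extends to cylinders of any dimension. The proof treats the time derivative as an elliptic right-hand side. It replaces the usual interface Carleman estimates by weighted bounds on fundamental solutions, which we obtain from the total variation measure and from higher integrability of the gradient.
\end{abstract}

\section{Introduction}\label{sec:intro}

We study whether a temperature can be steered to rest from a small region when the conductivity jumps across rough interfaces. In informal terms, given $y_0$ and $T>0$, we look for a control $v$ such that
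\begin{equation}\label{eq:heat}
  \left\{\begin{aligned}
    \rho\,\partial_t y-\dv(\sigma\nabla y)&=\mathbf 1_\omega v &&\text{in }(0,T)\times\Omega,\\
    y(0)=y_0,\quad y(T)&=0 &&\text{in }\Omega,
  \end{aligned}\right.
\end{equation}
where $\omega\subset\Omega$ is open, the scalar coefficients $\rho$ and $\sigma$ are bounded above and below, and homogeneous Dirichlet or Neumann conditions are imposed. Section~\ref{sec:statement} gives the exact setting. Discontinuous conductivities describe composites and polycrystals, in which grains have corners, three or more materials meet at a point, and interfaces run into the boundary.

For smooth coefficients, \eqref{eq:heat} is solvable by the theorems of Lebeau and Robbiano \cite{LR} and of Fursikov and Imanuvilov \cite{FI}. Their Carleman estimates have been extended to jumps across a smooth hypersurface by flattening it and analyzing the transmission conditions. This procedure is not available at a corner or a junction. To the best of our knowledge, null controllability has remained open in two dimensions even for coefficients that are constant on the cells of a general polygonal partition.

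Here we settle this problem in the plane. Our only regularity assumption is
\begin{equation}\label{eq:growth-intro}
  |D\sigma|(B_r(x)\cap\Omega)\le Mr\qquad\text{for all }x\in\R^2,\ r>0,
\end{equation}
where $|D\sigma|$ is the total variation measure. We show that every sum $u$ of eigenfunctions with eigenvalues at most $\lambda$ satisfies
\[
  \norm{u}_{L^2(\Omega)}\le \exp(C\lambda^{2/3+\eps})\,\norm{u}_{L^2(\omega)},
\]
and that \eqref{eq:heat} is solvable for all $y_0$, $T$, and $\omega$; see Theorems~\ref{thm:spectral} and~\ref{thm:control}.

The total variation setting and the approximation step follow the work of Clason, Kunisch, and Trautmann \cite{CKT} on optimal control of the coefficient in a wave equation. They describe a discontinuous coefficient only through pointwise bounds and its total variation. They move the time derivatives to the right-hand side of an elliptic equation, for which the higher integrability theory of Meyers and Gr\"oger \cite{Meyers,Groeger} holds regardless of jumps. The resulting estimates are proved for mollified coefficients and survive the limit. We use related tools for unique continuation, which \cite{CKT} does not consider. On a spectral subspace, the time derivative becomes a bounded matrix potential. A fundamental solution then differs from a meromorphic model by a factor controlled by a Riesz potential of $|D\sigma|$. The new step is to absorb this factor by one subharmonic weight, built from $|D\sigma|$, at all scales somewhat above the wavelength. At the smallest scales, higher integrability takes over.

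We now turn to earlier work. In one dimension, null controllability holds for coefficients of bounded variation \cite{FZ} and even for measurable ones \cite{AE}. In higher dimensions it holds for Lipschitz coefficients, see \cite{BM}, while from dimension three on it can fail for H\"older continuous matrices because eigenfunctions may have compact support \cite{Filonov}. Jumps across a smooth interface were treated in \cite{DOP} under a monotonicity condition. Le Rousseau and Robbiano \cite{LRR1,LRR2} removed this condition for smooth interfaces that stay away from the boundary, and theirs are the results closest to ours. Carleman estimates for anisotropic coefficients and for $C^{1,1}$ interfaces are proved in \cite{LRL,DFLVW}, and stratified media, whose interfaces reach the boundary, are studied in \cite{BDL}. Among our tools, the first-order form of the conductivity equation is the one used by Brown and Uhlmann \cite{BU}, and the representation of its solutions is the classical similarity principle \cite{Vekua}. Complex methods have also led to strong results on Landis' conjecture in the plane \cite{KSW,DKW,LMNN}. These concern real scalar equations and do not apply to sums of eigenfunctions.

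The paper proceeds as follows. Section~\ref{sec:statement} fixes the setting and collects the known results that we use. In Section~\ref{sec:elliptic} we construct the weight and the fundamental solutions and deduce propagation of smallness for elliptic systems. Section~\ref{sec:control} contains the spectral inequality and the controllability result. Admissible coefficients are illustrated in Section~\ref{sec:examples}.

\section{Problem statement}\label{sec:statement}

Fix $K,M\ge1$. For an open set $O\subset\R^2$, we define the admissible coefficients
\[
  \calA(O):=\bigl\{\sigma\in BV(O):\ K^{-1}\le\sigma\le K,\ \ |D\sigma|(B_r(x)\cap O)\le Mr\ \text{ for all }x\in\R^2,\ r>0\bigr\}.
\]
Both conditions are invariant under rigid motions and dilations. Let $\Omega\subset\R^2$ be a bounded domain with $C^2$ boundary, let $\omega\subset\Omega$ be open and nonempty, let $\sigma\in\calA(\Omega)$, and let $\rho$ be measurable with $K^{-1}\le\rho\le K$. We set $H:=L^2(\Omega,\rho\dd x)$ and take $V:=H^1_0(\Omega)$ or $V:=H^1(\Omega)$, according to the boundary condition. The form $\int_\Omega\sigma|\nabla u|^2$ on $V$ defines a nonnegative self-adjoint operator $L=-\rho^{-1}\dv(\sigma\nabla\,\cdot\,)$ on $H$ with compact resolvent. We write $E_\lambda$ for the span of its eigenfunctions with eigenvalues at most $\lambda$.

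We identify $\R^2$ with $\mathbb C$ and write $\partial,\bar\partial$ for the Wirtinger derivatives. For $U\in\R^n$, we denote by $|U|$ the maximum norm. No constant below depends on $n$.

\paragraph{Elliptic regularity}
Let $\sigma$ be measurable with $K^{-1}\le\sigma\le K$, and let $u\in H^1(B_{2r})$ solve $-\dv(\sigma\nabla u)=F$ with bounded $F$. Set $N:=\sup_{B_{2r}}|u|+r^2\sup_{B_{2r}}|F|$. By the Caccioppoli and De Giorgi estimates \cite[Ch.~8]{GT}, there are $C$ and $\beta>0$, depending only on $K$, such that
\begin{gather}
  \norm{\nabla u}_{L^2(B_r)}\le CN,\qquad |u(x)-u(x')|\le C\,(|x-x'|/r)^{\beta}N\quad(x,x'\in B_r),\label{eq:degiorgi}\\
  \sup_{B_r}|u|\le C\bigl(r^{-1}\norm{u}_{L^2(B_{2r})}+r\norm{F}_{L^2(B_{2r})}\bigr).\label{eq:locbd}
\end{gather}
By Meyers' theorem \cite{Meyers}, $\nabla u\in L^q(B_r)$ for some $q=q(K)>2$. If $F=0$, the accompanying reverse H\"older inequality holds with any exponent $p>0$ on the right \cite{IN}. In particular,
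\begin{equation}\label{eq:meyers}
  \frac1{|B_r|}\int_{B_r}|\nabla u|\le C(K,p)\Bigl(\frac1{|B_{2r}|}\int_{B_{2r}}|\nabla u|^p\Bigr)^{1/p}.
\end{equation}

\paragraph{Measures of linear growth}
Let $\mu$ be an absolutely continuous measure with $\mu(B_r(x))\le br$ for all discs, and define
\[
  I_r(x):=\int_{B_r(x)}\frac{\dd\mu(w)}{|x-w|}.
\]
Integrating by parts in the radius and using Fubini's theorem, respectively, we find for $r<r'$ that
\begin{equation}\label{eq:riesz}
  I_{r'}(x)-I_r(x)\le b+b\log\frac{r'}r,\qquad
  \int_{|x-w|\ge r}\frac{\dd\mu(w)}{|x-w|^2}\le\frac{2b}r,\qquad
  \frac1{|B_r|}\int_{B_r(x)}I_r\le4b.
\end{equation}
Riesz potentials of such measures are exponentially integrable \cite[Lem.~7.20]{GT}. This means that there are $p=p(b)>0$ and an absolute constant $C$ such that
\begin{equation}\label{eq:exp}
  \frac1{|B_{2r}|}\int_{B_{2r}(x)}\exp(p\,I_{10r})\le C\qquad\text{for all }x\text{ and }r.
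\end{equation}

\paragraph{Holomorphic peak functions}
The next lemma is a standard consequence of the theorems of Ohsawa--Takegoshi and H\"ormander.

\begin{lemma}\label{lem:peak}
Let $O\subset\mathbb C$ be a bounded domain and $t>0$, and let $\Theta$ be continuous with $\Delta\Theta\ge4t$ in $O$. If $B_{1/\sqrt t}(y)\subset O$, then there is a holomorphic function $h$ on $O$ with $h(y)=1$ and
\[
  \int_O|h|^2e^{-2\Theta}\le Ct^{-1}e^{-2\Theta(y)},
\]
where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
By scaling we may take $t=1$ and $y=0$. Since $\Theta$ is subharmonic, \cite{OT} provides a holomorphic $h_0$ on $B_1$ with $h_0(0)=1$ and $\int_{B_1}|h_0|^2e^{-2\Theta}\le Ce^{-2\Theta(0)}$. Let $\chi\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$. The function $\vartheta:=2\Theta+2\log|z|-|z|^2$ satisfies $\Delta\vartheta\ge4$. Hence \cite[\S4.4]{Hormander} yields $g$ with $\bar\partial g=h_0\bar\partial\chi$ and
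\[
  \int_O|g|^2e^{-\vartheta}\le C\int_O|h_0\bar\partial\chi|^2e^{-\vartheta}\le Ce^{-2\Theta(0)}.
\]
Near $0$, the function $g$ is holomorphic and $e^{-\vartheta}$ is not integrable, so $g(0)=0$. Since $e^{-2\Theta}\le e^{-\vartheta}$, we can take $h:=\chi h_0-g$.
\end{proof}

\section{The elliptic equation}\label{sec:elliptic}

Throughout this section we fix $\eps\in(0,1)$, and constants depend only on $K$, $M$, and $\eps$. We work on the squares
\[
  R_0:=[-1,1]^2\ \subset\ R:=[-2,2]^2\ \subset\ S:=(-8,8)^2
\]
with the function $\varphi(x):=x_1+\frac1{100}(2x_1^2-x_2^2)$, for which $\Delta\varphi=\frac1{50}$. A large parameter $k$ determines two lengths, one on each side of the wavelength $1/k$:
\[
  \delta:=k^{-1-\eta},\qquad s_0:=k^{-1+\eta},\qquad\text{where}\quad b:=KM,\quad \eta:=\frac{\eps}{6b}.
\]
We always assume that $k$ exceeds a sufficiently large constant.

Until Theorem~\ref{thm:smallness}, we also assume that $\sigma\in\calA(S)$ is Lipschitz continuous. Its Lipschitz constant will not enter any estimate. The measure $\mu:=|\nabla\log\sigma|\mathbf 1_S\dd x$ satisfies $\mu(B_r(x))\le br$. The effect of $\sigma$ on solutions will be measured by
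\[
  \mathcal D(z,y):=\frac1{4\pi}\int\frac{|z-y|}{|z-w|\,|y-w|}\dd\mu(w).
\]
We first construct a weight whose Laplacian absorbs the part of $\mathcal D$ that comes from scales above $s_0$. It is essential that the weight does not depend on $y$.

\begin{lemma}\label{lem:weight}
There are $\Phi\in C^1(\overline S)$ and smooth functions $\Psi_y$, $y\in S$, such that on $S$
\begin{enumerate}
\item $|\Phi-k\varphi|\le k/1000$, $\ |\nabla\Phi|\le2k$, and $\partial_1\Phi\ge k/2$;
\item $\Psi_y(y)=0$, $\ |\nabla\Psi_y|\le Ck$, and $\Delta(\Phi-\Psi_y)\ge k/50$;
\item for $z\ne y$ and $d:=|z-y|$,
\[
  \mathcal D(z,y)\le\Psi_y(z)+I_{\min\{d,\delta\}}(z)+I_\delta(y)+2b\eta\log k+2b.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\calS$ be the set of integer powers of $2$ in $[s_0,64]$. Fix $\xi\in C_c^\infty(B_2)$ with $0\le\xi\le1$ and $\xi=1$ on $B_1$, and set
\[
  p_s(z):=\frac1s\int\xi\Bigl(\frac{z-w}s\Bigr)\dd\mu(w),\qquad
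  \Psi_y(z):=\sum_{s\in\calS}\Bigl(1-\xi\Bigl(\frac{4(z-y)}s\Bigr)\Bigr)\bigl(p_s(z)+p_s(y)\bigr).
\]
Then $\Psi_y(y)=0$, and $|\nabla^jp_s(z)|\le Cs^{-1-j}\mu(B_{2s}(z))$ for $j=0,1,2$. Derivatives of the cutoff factor vanish unless $|z-y|\le s/2$, and in that case $p_s(y)\le s^{-1}\mu(B_{3s}(z))$. Consequently $|\nabla\Psi_y|\le C/s_0$ and
\[
  |\Delta\Psi_y(z)|\le m(z):=C_1\sum_{s\in\calS}s^{-3}\mu(B_{3s}(z))
\]
with an absolute constant $C_1$. The function $m$ is bounded, compactly supported, and independent of $y$.

Let $\psi$ be the logarithmic potential of $m$, shifted by a constant so that $\psi(0)=0$. Then $\Delta\psi=m$. For $z\in S$, Fubini's theorem and \eqref{eq:riesz} give
\[
  |\nabla\psi(z)|\le C\sum_{s\in\calS}\frac1s\int\frac{\dd\mu(w)}{|z-w|+s}\le C\,\frac{\log k}{s_0}=Ck^{1-\eta}\log k.
\]
On $S$ we have $\partial_1\varphi\ge0.68$ and $|\nabla\varphi|\le1.5$. Hence $\Phi:=k\varphi+\psi$ satisfies (i) and (ii) for large $k$.

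For (iii), consider first those $w$ with $|z-w|\le|y-w|$. There $|y-w|\ge d/2$, so the integrand in $\mathcal D$ is bounded both by $2/|z-w|$ and by $d/|z-w|^2$. We use the first bound in $B_d(z)$ and the second outside. By \eqref{eq:riesz}, these $w$ contribute at most $2I_d(z)+2b$ to the integral. The remaining $w$ are treated symmetrically, and so
\[
  \mathcal D(z,y)\le\tfrac12\bigl(I_d(z)+I_d(y)\bigr)+b.
\]
For $x\in\{y,z\}$, we split $I_d(x)$ at the radii $\delta$ and $s_0$. The middle part is estimated by \eqref{eq:riesz}, and the outer part is covered by the annuli $s/2\le|x-w|<s$ with $s\in\calS$ and $s<2d$. This yields
\[
  I_d(x)\le I_{\min\{d,\delta\}}(x)+b+2b\eta\log k+2\sum_{s\in\calS,\ s<2d}p_s(x).
\]
For $s<2d$, the cutoff factor in $\Psi_y(z)$ equals $1$, and (iii) follows.
\end{proof}

The similarity principle \cite{Vekua} attaches a fundamental solution to every holomorphic function. We include the short proof.

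\begin{lemma}\label{lem:vekua}
Let $y\in S$, and let $h$ be holomorphic in $S$ with $h(y)=1$. Then there is a real function $G\in W^{1,1}_{\mathrm{loc}}(S)\cap H^1_{\mathrm{loc}}(S\setminus\{y\})$ with
\begin{equation}\label{eq:fundamental}
  \int_S\sigma\nabla G\cdot\nabla\zeta=-4\pi\sqrt{\sigma(y)}\,\zeta(y)\qquad\text{for all }\zeta\in C_c^1(S)
\end{equation}
and
\begin{equation}\label{eq:pointwise}
  |\nabla G(z)|\le2\sqrt K\,e^{\mathcal D(z,y)}\frac{|h(z)|}{|z-y|}\qquad\text{for a.e. }z\in S.
\end{equation}
\end{lemma}
\begin{proof}
Set $Q:=\frac12\partial\log\sigma$, so that $|Q|=\frac14|\nabla\log\sigma|$ is bounded. For measurable $\alpha$ with $|\alpha|\le|Q|$, define
\[
  g_\alpha(z):=\frac1\pi\int_S\alpha(w)\Bigl(\frac1{z-w}-\frac1{y-w}\Bigr)\dd w.
\]
Then $\bar\partial g_\alpha=\alpha$, $g_\alpha(y)=0$, and $|g_\alpha(z)|\le\mathcal D(z,y)$. The functions $g_\alpha$ are uniformly H\"older continuous and form a compact convex subset of $C(\overline S)$. To $g$ in this set we associate $f:=e^gh/(z-y)$ and then $g_\alpha$ with $\alpha:=-Q\bar f/f$. This map is continuous, so it has a fixed point by Schauder's theorem. The corresponding $f$ satisfies
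\[
  \bar\partial f=-Q\bar f+\pi\boldsymbol\delta_y,
\]
where $\boldsymbol\delta_y$ is the Dirac measure at $y$. It follows that
\begin{align*}
  \bar\partial(\sigma^{-1/2}f)&=-\sigma^{-1/2}(Q\bar f+\bar Qf)+\pi\sigma(y)^{-1/2}\boldsymbol\delta_y,\\
  \bar\partial(\sigma^{1/2}f)&=\sigma^{1/2}(\bar Qf-Q\bar f)+\pi\sigma(y)^{1/2}\boldsymbol\delta_y.
\end{align*}
The first distribution is real. Hence the form $\operatorname{Re}(\sigma^{-1/2}f\dd z)$ is closed, and there is a real $G$ with $\partial G=\sigma^{-1/2}f$. This gives \eqref{eq:pointwise} and the stated regularity. The second identity shows that $\dv(\sigma\nabla G)=4\operatorname{Re}\bar\partial(\sigma\,\partial G)=4\pi\sigma(y)^{1/2}\boldsymbol\delta_y$.
\end{proof}

The bound \eqref{eq:pointwise} cannot be integrated as it stands, because $e^{\mathcal D}$ is uniformly integrable only to a small power when the jumps are large. Higher integrability overcomes this.

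\begin{proposition}\label{prop:green}
For every $x_0\in R_0$ there are $y\in B_\delta(x_0)$ and a function $G$ as in Lemma~\ref{lem:vekua} such that
\begin{equation}\label{eq:green}
  \int_R\bigl(|\nabla G|+k|G|\bigr)e^{-\Phi}\le Ck^{-1/2+\eps/2}e^{-\Phi(y)}.
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{eq:riesz}, we can choose $y\in B_\delta(x_0)$ with $I_\delta(y)\le4b$. Apply Lemma~\ref{lem:peak} on $S$ with $\Theta:=\Phi-\Psi_y$ and $t:=k/200$, and let $G$ be the fundamental solution attached to the resulting $h$.

\emph{Step 1: the gradient.} For $z\in S':=[-7,7]^2$, set $\hat h(z):=e^{-\Theta(z)}\sup_{B_{2\delta}(z)}|h|$. Since $|\nabla\Theta|\le Ck$ and $k\delta\le1$, the mean value inequality gives $\hat h(z)^2\le C\delta^{-2}\int_{B_{3\delta}(z)}|h|^2e^{-2\Theta}$. As $\Theta(y)=\Phi(y)$, we obtain
\begin{equation}\label{eq:hhat}
  \norm{\hat h}_{L^2(S')}+\delta\norm{\hat h}_{L^\infty(S')}\le Ck^{-1/2}e^{-\Phi(y)}.
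\end{equation}

For $z\in S'\setminus\{y\}$, let $r=r(z):=\min\{\delta,|z-y|/8\}$. If $z'\in B_{2r}(z)$, then $|z'-y|\ge\frac34|z-y|$ and $\min\{|z'-y|,\delta\}\le10r$. Thus \eqref{eq:pointwise} and Lemma~\ref{lem:weight} give
\[
  |\nabla G(z')|\,e^{-\Phi(z)}\le Ck^{2b\eta}\,\frac{\hat h(z)}{|z-y|}\,\exp\bigl(I_{10r}(z')\bigr).
\]
In $B_{2r}(z)$, the function $G$ solves the homogeneous equation. We apply \eqref{eq:meyers} with the exponent $p$ from \eqref{eq:exp} and find
\begin{equation}\label{eq:average}
  \frac{e^{-\Phi(z)}}{|B_r|}\int_{B_r(z)}|\nabla G|\le Ck^{2b\eta}\,\frac{\hat h(z)}{|z-y|}.
\end{equation}

The function $r(\cdot)$ is $\frac18$-Lipschitz. Hence $|x-z|<r(x)/2$ implies $x\in B_{r(z)}(z)$ and $r(z)\le2r(x)$. By Fubini's theorem, the integral of the left-hand side of \eqref{eq:average} over $S'$ therefore dominates a multiple of $\int_{R'}|\nabla G|e^{-\Phi}$, where $R':=[-6,2]\times[-2,2]$. On the right-hand side we use the $L^\infty$ bound from \eqref{eq:hhat} in $B_\delta(y)$ and the Cauchy--Schwarz inequality outside. Since $3b\eta=\eps/2$, this gives
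\begin{equation}\label{eq:gradG}
  \int_{R'}|\nabla G|e^{-\Phi}\le Ck^{2b\eta}k^{-1/2}\sqrt{\log k}\;e^{-\Phi(y)}\le Ck^{-1/2+\eps/2}e^{-\Phi(y)}.
\end{equation}

\emph{Step 2: the function.} Add a constant to $G$ so that it has mean zero on $R'':=[-6,-5]\times[-2,2]$. For a.e.\ $x\in R$ we have
\[
  |G(x)|\le\int_{-6}^{-5}|G(t,x_2)|\dd t+\int_{-6}^{x_1}|\partial_1G(t,x_2)|\dd t.
\]
Because $\partial_1\Phi\ge k/2$, we also have $\int_t^2e^{-\Phi(x_1,x_2)}\dd x_1\le\frac2ke^{-\Phi(t,x_2)}$. Multiplying by $e^{-\Phi}$, integrating, and using Poincar\'e's inequality on $R''$, we get
\[
  \int_R|G|e^{-\Phi}\le\Bigl(C\sup_Re^{-\Phi}\sup_{R''}e^{\Phi}+\frac2k\Bigr)\int_{R'}|\nabla G|e^{-\Phi}.
\]
Finally, $\varphi\le-4.5$ on $R''$ and $\varphi\ge-2.1$ on $R$. The product of the two suprema is thus at most $e^{-2k}$, and \eqref{eq:gradG} completes the proof.
\end{proof}

We can now treat systems of differential inequalities
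\begin{equation}\label{eq:system}
  |\dv(\sigma\nabla U)|\le\lambda\,(|U|+\gamma),\qquad\lambda\ge1,\quad\gamma\ge0,
\end{equation}
for bounded $\R^n$-valued functions $U$ of class $H^1$. Such functions are continuous by \eqref{eq:degiorgi}.

\begin{proposition}\label{prop:maximum}
There is a constant $C_2$ such that, if $U$ satisfies \eqref{eq:system} in $S$ and $k\ge k_0:=C_2\lambda^{2/3+\eps}$, then
\[
  \sup_R|U|e^{\Phi}\le Ck^2\sup_{R\setminus R_0}(|U|+\gamma)e^{\Phi}.
\]
\end{proposition}
\begin{proof}
Since $(\frac23+\eps)(\frac32-\frac\eps2)\ge1$, we have $\lambda k^{-3/2+\eps/2}\le1/C_2$. Denote the supremum on the left by $\calM$ and the one on the right by $\calZ$. We may assume that $\calM>\calZ$, so that $\calM$ is attained at some $x_0\in R_0$. As $\Phi$ increases in $x_1$, we have $\gamma e^\Phi\le\calZ$ on all of $R$.

Choose a component $u$ of $U$ with $|u(x_0)|=|U(x_0)|$, and set $F:=-\dv(\sigma\nabla u)$. On $R$,
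\[
  |u|\le\calM e^{-\Phi},\qquad|F|\le2\lambda\calM e^{-\Phi}.
\]
Let $y$ and $G$ be given by Proposition~\ref{prop:green}. We apply \eqref{eq:degiorgi} in $B_{1/k}(x_0)$, where $\Phi$ varies by a bounded amount. Since $\lambda\le k^2$, this gives $|u(y)-u(x_0)|\le Ck^{-\beta\eta}\calM e^{-\Phi(x_0)}$. For large $k$ we conclude that
\begin{equation}\label{eq:near}
  \calM\le Ce^{\Phi(y)}|u(y)|.
\end{equation}

Let $\chi\in C_c^\infty((-\frac32,\frac32)^2)$ satisfy $0\le\chi\le1$ and equal $1$ on $[-\frac54,\frac54]^2$. Because $\sigma$ is Lipschitz, $u$ is of class $C^1$. We may therefore test \eqref{eq:fundamental} with $\chi u$ and the equation for $u$ with $\chi G$. This yields
\begin{equation}\label{eq:representation}
  4\pi\sqrt{\sigma(y)}\,u(y)=-\int\chi GF+\int\sigma\,(G\nabla u-u\nabla G)\cdot\nabla\chi.
\end{equation}
By \eqref{eq:green}, the first integral is at most $C\lambda k^{-3/2+\eps/2}\calM e^{-\Phi(y)}$ in absolute value.

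For the second, cover the support of $\nabla\chi$ by squares $P$ from a grid of side $\delta$. Their dilates $3P$ lie in $R\setminus R_0$, and $\Phi$ varies by a bounded amount on each of them. The estimate \eqref{eq:degiorgi} and the embedding $W^{1,1}(P)\subset L^2(P)$ give
\[
  \norm{u}_{L^\infty(P)}+\norm{\nabla u}_{L^2(P)}\le C\calZ\inf_Pe^{-\Phi},\qquad
  \norm{G}_{L^2(P)}\le C\int_P\bigl(\delta^{-1}|G|+|\nabla G|\bigr).
\]
Summing over $P$ and using \eqref{eq:green}, we bound the second integral by $C\delta^{-1}\calZ e^{-\Phi(y)}$. Together with \eqref{eq:near}, this shows that $\calM\le(C/C_2)\calM+Ck^2\calZ$, where $C$ does not depend on $C_2$. The claim follows for $C_2$ large enough.
\end{proof}

It remains to eliminate the weight and the Lipschitz assumption. We set $a:=1/400$ and
\[
  P_+:=[0,2]\times[-2,2],\qquad P_-:=[-a,0]\times[-a,a],\qquad\hat S:=(-9,9)^2.
\]

\begin{theorem}\label{thm:smallness}
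Let $\sigma\in\calA(\hat S)$ be arbitrary, and let $U$ satisfy \eqref{eq:system} in $\hat S$. Set $X:=\sup_{\hat S}|U|+\gamma$ and $Y:=\sup_{P_+}|U|+\gamma$. Then, with $\theta:=1/1000$,
\begin{equation}\label{eq:smallness}
  \sup_{P_-}|U|\le\exp(C\lambda^{2/3+\eps})\,Y^\theta X^{1-\theta}.
\end{equation}
\end{theorem}
\begin{proof}
We may assume that $\gamma>0$.

\emph{Step 1: Lipschitz coefficients.} This step uses $U$ and $\sigma$ only on $S$. By Lemma~\ref{lem:weight}\,(i), we have $\Phi\ge-0.004k$ on $P_-$ and $\Phi\le2.1k$ on $P_+$. At points of $R\setminus R_0$ with $x_1\le0$ we have $\varphi\le-0.01$, and hence $\Phi\le-0.009k$. Proposition~\ref{prop:maximum} therefore gives
\[
  \sup_{P_-}|U|\le C\bigl(e^{-k/250}X+e^{3k}Y\bigr)\qquad\text{for all }k\ge k_0.
\]
If $\frac14\log(X/Y)\ge k_0$, we take this number as $k$ and obtain \eqref{eq:smallness}. Otherwise $X\le e^{4k_0}Y$, and \eqref{eq:smallness} is immediate.

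\emph{Step 2: general coefficients.} Let $\sigma_j$ be mollifications of $\sigma$ that converge almost everywhere. Averaging over translations preserves both conditions in the definition of $\calA$, so $\sigma_j\in\calA(S)$ for large $j$. Define $U_j\in U+H^1_0(S;\R^n)$ by $\dv(\sigma_j\nabla U_j)=\dv(\sigma\nabla U)$. Then
\[
  \dv\bigl(\sigma_j\nabla(U_j-U)\bigr)=\dv\bigl((\sigma-\sigma_j)\nabla U\bigr).
\]
By Meyers' theorem, $\nabla U\in L^q(S)$ with $q>2$. Hence \cite[Thm.~8.16]{GT} and dominated convergence give
\[
  \gamma_j:=\sup_S|U_j-U|\le C\norm{(\sigma-\sigma_j)\nabla U}_{L^q(S)}\to0.
\]
The pair $(\sigma_j,U_j)$ satisfies \eqref{eq:system} in $S$ with $\gamma+\gamma_j$ in place of $\gamma$. We apply Step~1 and let $j\to\infty$.
\end{proof}

\begin{remark}
The exponent $2/3$ in \eqref{eq:smallness} cannot be lowered, even for $\sigma\equiv1$ and $n=2$. Meshkov \cite{Meshkov} constructed a nonzero complex function on $\R^2$ with $|\Delta u|\le C|u|$ and $|u(x)|\le C\exp(-c|x|^{4/3})$, and its rescalings rule out any smaller exponent. Thus the jumps cost at most the factor $\lambda^\eps$.
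\end{remark}

\section{Spectral inequality and null controllability}\label{sec:control}

We return to the setting of Section~\ref{sec:statement}. Constants may now depend also on $\Omega$ and $\omega$, but not on the particular $\sigma$ and $\rho$. We fix a disc $D$ whose concentric triple $3D$ lies in $\omega$, and we first make Theorem~\ref{thm:smallness} global.

\begin{proposition}\label{prop:global}
Let $\eps\in(0,1)$, $\lambda\ge1$, and $\gamma\ge0$. Suppose that $U\in V^n$ is bounded and satisfies $\int_\Omega\sigma\nabla U\cdot\nabla\zeta=\int_\Omega F\zeta$ for all $\zeta\in V$, where $|F|\le\lambda(|U|+\gamma)$. Then
\[
  \sup_\Omega|U|+\gamma\le\exp(C\lambda^{2/3+\eps})\Bigl(\sup_D|U|+\gamma\Bigr).
\]
\end{proposition}
\begin{proof}
Put $X:=\sup_\Omega|U|+\gamma$ and $Y:=\sup_D|U|+\gamma$. Call $x\in\overline\Omega$ \emph{reachable} if there are a neighborhood $N$ of $x$ and constants $C$ and $\theta'\in(0,1)$, independent of $\sigma$, $\lambda$, $\gamma$, $n$, and $U$, such that
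\begin{equation}\label{eq:reachable}
  \sup_{N\cap\Omega}|U|+\gamma\le\exp(C\lambda^{2/3+\eps})\,Y^{\theta'}X^{1-\theta'}.
\end{equation}
The reachable points form a relatively open set that contains $D$. Since $Y\le X$, an estimate of the form \eqref{eq:reachable} holds on every compact set of reachable points.

Suppose that an open disc $D'$ consists of reachable points and that $x\in\partial D'\cap\Omega$. Choose coordinates in which $x=(-a\ell/2,0)$ and the first axis points from $x$ to the center of $D'$. For small $\ell$, we have $\ell\hat S\subset\Omega$. Moreover, $\ell P_+$ is a compact subset of $D'$, because $\partial D'$ deviates from its tangent only by $O(\ell^2)$ at this scale. As $x$ is an interior point of $\ell P_-$, the rescaled Theorem~\ref{thm:smallness} shows that $x$ is reachable. If some point of $\Omega$ were not reachable, then by connectedness such a point would lie on the boundary of a disc of reachable points. Hence all of $\Omega$ is reachable.

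Now let $x\in\partial\Omega$. By the Kellogg--Warschawski theorem \cite[\S3.3]{Pommerenke}, there is a bi-Lipschitz conformal map from a half-disc onto a neighborhood of $x$ in $\Omega$ that sends the diameter into $\partial\Omega$ and the center to $x$. The pullbacks of $\sigma$ and $U$ satisfy the same assumptions, with $M$ and $\lambda$ multiplied by constants. Extend $\sigma$ evenly across the diameter. Extend $U$ oddly in the Dirichlet case and evenly in the Neumann case. The even extension creates no variation on the diameter, so we obtain an admissible coefficient and a solution of \eqref{eq:system} in the full disc. The preceding argument, applied to a small disc in the half-disc that touches the center, shows that $x$ is reachable.

By compactness, $X\le\exp(C\lambda^{2/3+\eps})Y^{\theta'}X^{1-\theta'}$ for some $\theta'>0$, which is the claim.
\end{proof}

We apply this to the time derivatives of a solution of the heat equation, that is, to the powers of $L$.

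\begin{theorem}\label{thm:spectral}
For every $\eps>0$ there is a constant $C=C(\Omega,\omega,K,M,\eps)$ such that
\begin{equation}\label{eq:spectral}
  \norm{u}_{L^2(\Omega)}\le\exp(C\lambda^{2/3+\eps})\,\norm{u}_{L^2(\omega)}\qquad\text{for all }\lambda\ge1\text{ and }u\in E_\lambda.
\end{equation}
\end{theorem}
\begin{proof}
We may assume that $\eps<1$ and $\norm{u}_H=1$. All $L^2$ norms in this proof are taken with respect to $\rho\dd x$. Set $k:=2\lambda^{2/3+\eps/2}$ and $u_m:=(e\lambda)^{-m}L^mu$, so that $\norm{u_m}_H\le e^{-m}$.

\emph{Step 1: some $u_m$ is not too small on $2D$.} The estimate \eqref{eq:locbd}, applied after the above reflection near $\partial\Omega$, gives
\[
  \sup_\Omega|u_m|\le C\bigl(\norm{u_m}_H+\norm{Lu_m}_H\bigr)\le C_0\lambda e^{-m}.
\]
Since $-\dv(\sigma\nabla u_m)=e\lambda\rho\,u_{m+1}$, the vector $U:=(u_0,\dots,u_n)$ satisfies the hypotheses of Proposition~\ref{prop:global} with $eK\lambda$ in place of $\lambda$ and with $\gamma:=C_0\lambda e^{-n}$. Using that proposition with $\eps/2$, we obtain
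\[
  c\le\sup_\Omega|U|\le e^{Ck}\Bigl(\sup_D|U|+C_0\lambda e^{-n}\Bigr),
\]
where $c>0$ and $C$ do not depend on $n$. We can thus choose $n\le C'k$ so that the last term contributes at most $c/2$. Then $\sup_D|u_m|\ge e^{-Ck}$ for some $m\le n$, with a larger $C$. By \eqref{eq:locbd}, there is an $m\le n+1$ with
\begin{equation}\label{eq:lower}
  \norm{L^mu}_{L^2(2D)}\ge\norm{u_m}_{L^2(2D)}\ge e^{-Ck}.
\end{equation}

\emph{Step 2: local bounds for $L^mu$.} Let $\kappa:=\norm{u}_{L^2(\omega)}\le1$ and $w(t):=\cos(t\sqrt L)u$. The wave equation associated with $L$ propagates with speed at most $K$, also for measurable coefficients \cite{Sikora}. Hence there is $\tau\in(0,1)$, depending only on $D$ and $K$, such that $\cos(t\sqrt L)(\mathbf 1_{\Omega\setminus\omega}u)$ vanishes on $2D$ for real $|t|\le\tau$. It follows that
\[
  \norm{w(t)}_{L^2(2D)}\le\kappa\qquad\text{for }t\in[-\tau,\tau].
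\]
On the other hand, $w$ is entire, and $\norm{w(t)}_H\le e^{2\sqrt\lambda}$ for complex $|t|\le2\tau$. We apply the two-constants theorem to the subharmonic function $\log\norm{w(t)}_{L^2(2D)}$ in the disc $|t|<2\tau$ slit along $[-\tau,\tau]$. This gives $\norm{w(t)}_{L^2(2D)}\le\kappa^{\theta_1}e^{2\sqrt\lambda}$ for complex $|t|\le\tau$, with an absolute constant $\theta_1>0$. Since $w^{(2m)}(0)=(-L)^mu$, Cauchy's estimate yields
\[
  \norm{L^mu}_{L^2(2D)}\le(2m)!\,\tau^{-2m}\kappa^{\theta_1}e^{2\sqrt\lambda}.
\]
We compare this with \eqref{eq:lower} and recall that $m\le Ck$. The result is $\kappa\ge e^{-Ck\log k}\ge\exp(-C\lambda^{2/3+\eps})$.
\end{proof}

Because Proposition~\ref{prop:global} allows arbitrary systems, the same proof covers fibered media in any dimension.

\begin{corollary}\label{cor:cylinder}
Let $\Omega'\subset\R^{d-2}$, $d\ge3$, be a bounded smooth domain, and regard $\sigma$ and $\rho$ as functions on $\Omega\times\Omega'$ that do not depend on the last $d-2$ variables. Then \eqref{eq:spectral} holds on $\Omega\times\Omega'$, with Dirichlet or with Neumann conditions, for every nonempty open $\omega\subset\Omega\times\Omega'$.
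\end{corollary}
\begin{proof}
Choose a disc $D$ and a ball $D'$ with $3D\times3D'\subset\omega$. Let $(e_l,\nu_l)$ be the orthonormal eigenpairs of $-\Delta$ on $\Omega'$. The operator $L$ leaves each subspace $H\otimes e_l$ invariant and is bounded below there by $K^{-2}\nu_l$. Hence $u_m=\sum_lu_m^l\otimes e_l$, where the sum runs over the at most $C\lambda^{(d-2)/2}$ indices with $\nu_l\le K^2\lambda$. In $\Omega$,
\[
  -\dv(\sigma\nabla u_m^l)=e\lambda\rho\,u_{m+1}^l-\sigma\nu_l\,u_m^l.
\]
Step~1 above therefore applies to $U:=(u_m^l)_{m\le n,\,l}$, with $c$ replaced by $c\lambda^{-(d-2)/4}$. It gives $m\le Ck$ with $\norm{u_m}_{L^2(2D\times\Omega')}\ge e^{-Ck}$.

For a.e.\ $x\in 2D$, we apply to $u_m(x,\cdot)$ the classical spectral inequality $\norm{\cdot}_{L^2(\Omega')}\le e^{C\sqrt\lambda}\norm{\cdot}_{L^2(2D')}$, which is valid on the span of these $e_l$ \cite{JL,BM}. This yields \eqref{eq:lower} on $2D\times2D'$. Step~2 is unchanged.
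\end{proof}

We finally use the method of Lebeau and Robbiano in the following form \cite{Miller,BP}. If $\norm{u}_H\le\exp(C\lambda^{\nu})\norm{u}_{L^2(\omega)}$ for all $\lambda\ge1$ and $u\in E_\lambda$, where $0<\nu<1$, then there is a $C'$, depending only on $C$, $\nu$, and $K$, such that
\begin{equation}\label{eq:observability}
  \norm{e^{-TL}u}_H^2\le C'\exp\bigl(C'T^{-\nu/(1-\nu)}\bigr)\int_0^T\norm{e^{-tL}u}_{L^2(\omega)}^2\dd t
\end{equation}
for all $T>0$ and $u\in H$.

\begin{theorem}\label{thm:control}
Let $\sigma\in\calA(\Omega)$ and $\eps>0$. For every $T>0$ and $y_0\in L^2(\Omega)$, there is a control $v\in L^2((0,T)\times\omega)$ that solves \eqref{eq:heat} and satisfies
\[
  \norm{v}_{L^2((0,T)\times\omega)}\le C\exp(CT^{-2-\eps})\,\norm{y_0}_{L^2(\Omega)},\qquad C=C(\Omega,\omega,K,M,\eps).
\]
The same holds on the cylinders of Corollary~\ref{cor:cylinder}, with $C$ depending also on $\Omega'$.
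\end{theorem}
\begin{proof}
Choose $\nu\in(\frac23,1)$ with $\nu/(1-\nu)=2+\eps$. Theorem~\ref{thm:spectral}, or Corollary~\ref{cor:cylinder}, gives \eqref{eq:observability}. Consequently, the linear functional
\[
  \bigl(t\mapsto\mathbf 1_\omega e^{-(T-t)L}u\bigr)\ \longmapsto\ -(y_0,e^{-TL}u)_H,\qquad u\in H,
\]
is well defined on a subspace of $L^2((0,T)\times\omega)$, and its norm obeys the stated bound. Let $v$ be a Riesz representative of minimal norm. By Duhamel's formula, the corresponding state satisfies
\[
  (y(T),u)_H=(y_0,e^{-TL}u)_H+\int_0^T\!\!\int_\omega v\,e^{-(T-t)L}u\dd x\dd t=0\qquad\text{for all }u\in H.\qedhere
\]
\end{proof}

\section{Examples}\label{sec:examples}

We give two families of coefficients to which the results apply. In both, the heat capacity $\rho$ can be any measurable function between two positive constants.

\paragraph{Composites with corners and junctions}
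Let $\Gamma\subset\overline\Omega$ be closed with $\mathcal H^1(\Gamma\cap B_r(x))\le C_\Gamma r$ for all discs. Let $\sigma\in W^{1,\infty}(\Omega\setminus\Gamma)$ satisfy $K^{-1}\le\sigma\le K$. By \cite[Prop.~4.4]{AFP}, $\sigma\in BV(\Omega)$ and $|D\sigma|\le|\nabla\sigma|\dd x+2K\,\mathcal H^1|_\Gamma$, so \eqref{eq:growth-intro} holds. Every finite union of Lipschitz graphs is an admissible $\Gamma$, whether the graphs cross, touch, or end on $\partial\Omega$. This includes checkerboards, polygonal grain structures, and touching inclusions, with no restriction on the size or sign of the jumps. In particular, it includes piecewise constant (multi-bang) coefficients, as sought in \cite{CKT}, on any such partition. By Corollary~\ref{cor:cylinder}, prisms over these cross-sections are covered as well.

\paragraph{Dense interfaces}
Let $O_j\subset\R^2$ be arbitrary convex sets, and set $\sigma:=1+\sum_{j\ge1}2^{-j}\mathbf 1_{O_j}$. The boundary of a convex set has length at most $2\pi r$ inside a disc of radius $r$. Hence $\sigma\in\calA(\Omega)$ with $K=2$ and $M=2\pi$. For suitable $O_j$, the coefficient is continuous on no open set, so that not even the control region contains a smooth patch.

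\section{Conclusion}

We proved a spectral inequality and null controllability for the planar heat equation under a scale-invariant bound on the total variation of a scalar diffusion coefficient. No smoothness, separation, or ordering of the interfaces is needed, and the constants are uniform over the admissible class. The argument reduces the problem to an elliptic system, whose fundamental solutions are controlled by the total variation measure at large scales and by higher integrability at small scales.

Several questions remain. We do not know whether the exponent $2/3+\eps$ in \eqref{eq:spectral} can be lowered to the value $1/2$ known for smooth coefficients; Meshkov's example shows that this would require more than the inequality \eqref{eq:system}. Our proof also does not cover coefficients of bounded variation that violate \eqref{eq:growth-intro}, anisotropic jumps, or nonsmooth interfaces in three dimensions other than cylindrical ones.

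\begin{thebibliography}{99}\small
\bibitem{AE} G.~Alessandrini and L.~Escauriaza, Null-controllability of one-dimensional parabolic equations, \emph{ESAIM Control Optim. Calc. Var.} 14 (2008).
\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.
\bibitem{BP} K.~Beauchard and K.~Pravda-Starov, Null-controllability of hypoelliptic quadratic differential equations, \emph{J. \'Ec. polytech. Math.} 5 (2018).
\bibitem{BDL} A.~Benabdallah, Y.~Dermenjian, and J.~Le Rousseau, Carleman estimates for stratified media, \emph{J. Funct. Anal.} 260 (2011).
\bibitem{BU} R.~M.~Brown and G.~Uhlmann, Uniqueness in the inverse conductivity problem for nonsmooth conductivities in two dimensions, \emph{Comm. Partial Differential Equations} 22 (1997).
\bibitem{BM} N.~Burq and I.~Moyano, Propagation of smallness and control for heat equations, \emph{J. Eur. Math. Soc.} 25 (2023).
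\bibitem{CKT} C.~Clason, K.~Kunisch, and P.~Trautmann, Optimal control of the principal coefficient in a scalar wave equation, arXiv:1912.08672.
\bibitem{DKW} B.~Davey, C.~Kenig, and J.-N.~Wang, The Landis conjecture for variable coefficient second-order elliptic PDEs, arXiv:1510.04762.
\bibitem{DFLVW} M.~Di Cristo, E.~Francini, C.-L.~Lin, S.~Vessella, and J.-N.~Wang, Carleman estimate for second order elliptic equations with Lipschitz leading coefficients and jumps at an interface, \emph{J. Math. Pures Appl.} 108 (2017).
\bibitem{DOP} A.~Doubova, A.~Osses, and J.-P.~Puel, Exact controllability to trajectories for semilinear heat equations with discontinuous diffusion coefficients, \emph{ESAIM Control Optim. Calc. Var.} 8 (2002).
\bibitem{FZ} E.~Fern\'andez-Cara and E.~Zuazua, On the null controllability of the one-dimensional heat equation with BV coefficients, \emph{Comput. Appl. Math.} 21 (2002).
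\bibitem{Filonov} N.~Filonov, Second-order elliptic equation of divergence form having a compactly supported solution, \emph{J. Math. Sci.} 106 (2001).
\bibitem{FI} A.~V.~Fursikov and O.~Yu.~Imanuvilov, \emph{Controllability of Evolution Equations}, Seoul National University, 1996.
\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.
\bibitem{Groeger} K.~Gr\"oger, A $W^{1,p}$-estimate for solutions to mixed boundary value problems for second order elliptic differential equations, \emph{Math. Ann.} 283 (1989).
\bibitem{Hormander} L.~H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.
\bibitem{IN} T.~Iwaniec and C.~A.~Nolder, Hardy--Littlewood inequality for quasiregular mappings in certain domains in $\R^n$, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 10 (1985).
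\bibitem{JL} D.~Jerison and G.~Lebeau, Nodal sets of sums of eigenfunctions, in \emph{Harmonic Analysis and Partial Differential Equations}, University of Chicago Press, 1999.
\bibitem{KSW} C.~Kenig, L.~Silvestre, and J.-N.~Wang, On Landis' conjecture in the plane, \emph{Comm. Partial Differential Equations} 40 (2015).
\bibitem{LR} G.~Lebeau and L.~Robbiano, Contr\^ole exact de l'\'equation de la chaleur, \emph{Comm. Partial Differential Equations} 20 (1995).
\bibitem{LRL} J.~Le Rousseau and N.~Lerner, Carleman estimates for anisotropic elliptic operators with jumps at an interface, \emph{Anal. PDE} 6 (2013).
\bibitem{LRR1} J.~Le Rousseau and L.~Robbiano, Carleman estimate for elliptic operators with coefficients with jumps at an interface in arbitrary dimension and application to the null controllability of linear parabolic equations, \emph{Arch. Ration. Mech. Anal.} 195 (2010).
\bibitem{LRR2} J.~Le Rousseau and L.~Robbiano, Local and global Carleman estimates for parabolic operators with coefficients with jumps at interfaces, \emph{Invent. Math.} 183 (2011).
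\bibitem{LMNN} A.~Logunov, E.~Malinnikova, N.~Nadirashvili, and F.~Nazarov, The Landis conjecture on exponential decay, arXiv:2007.07034.
\bibitem{Meshkov} V.~Z.~Meshkov, On the possible rate of decay at infinity of solutions of second order partial differential equations, \emph{Math. USSR-Sb.} 72 (1992).
\bibitem{Meyers} N.~G.~Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).
\bibitem{Miller} L.~Miller, A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups, \emph{Discrete Contin. Dyn. Syst. Ser. B} 14 (2010).
\bibitem{OT} T.~Ohsawa and K.~Takegoshi, On the extension of $L^2$ holomorphic functions, \emph{Math. Z.} 195 (1987).
\bibitem{Pommerenke} Ch.~Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.
\bibitem{Sikora} A.~Sikora, Riesz transform, Gaussian bounds and the method of wave equation, \emph{Math. Z.} 247 (2004).
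\bibitem{Vekua} I.~N.~Vekua, \emph{Generalized Analytic Functions}, Pergamon Press, 1962.
\end{thebibliography}

\end{document}
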